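# Complete Bergman Kernel Expansions for Semiample Line Bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be the pullback of a positive line bundle under an arbitrary nonconstant holomorphic map. We prove that the Bergman kernel of $L^k$ has a complete asymptotic expansion at every point. The expansion runs in fractional powers of $k$, and its coefficients are rational functions of $\log k$. The map need not be generically finite, and its fibres may have any singularities. The expansion is locally uniform along the strata of a finite stratification. As an application, we extend the Tian–Catlin–Zelditch expansion to all singular points of normal projective varieties. For metrics that are not pullbacks, we obtain the same expansion at finite-type points where the curvature is radial to leading order along every curve, with no homogeneity assumption.

## 1. Introduction and main results

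Let $(L,h)$ be a Hermitian holomorphic line bundle over a compact complex manifold $X$ of dimension $n$, and let $B_k$ be the Bergman kernel of $L^k$. For positive curvature, $B_k(p,p)$ has an expansion in the powers $k^n,k^{n-1},\dots$. The first term is due to Tian [Tia90], and the whole series to Catlin [Cat99] and Zelditch [Zel98]. See [DLM06, MM07] for further developments, including orbifolds.

For semipositive curvature, complete expansions are known in several special situations. Hsiao and Marinescu [HM14] treated the points where the curvature is positive. Marinescu and Savale [MS24] treated finite-type points on Riemann surfaces. In higher dimension, Cho, Kamimoto and Nose [CKN11] considered torus-invariant quasihomogeneous models. Chiang [Chi26] obtained expansions at quasihomogeneous points of good finite type in the ample locus, and in particular at locally finite ramification points of corank one.

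Without quasihomogeneity, logarithms appear, as Herbort [Her83] discovered for domains. Kamimoto [Kam04] analysed torus-invariant model domains through Newton polyhedra. Chen and Lee [CL09] determined the order of growth on model domains defined by sums of squares. For line bundles that are not big, Finski [Fin26] proved weak convergence of Bergman measures along the Kodaira–Iitaka map.

In this paper we treat all pullbacks of positive line bundles, at all points and to all orders. No assumption of finite type, symmetry or bigness is made, and the point may lie outside the ample locus. For these metrics we also answer the question raised in [Chi26] of whether the expansion is uniform along a possibly singular degenerate locus.

Our approach does not use a rescaled model. We filter the germs of sections along a fibre by their order of vanishing on a resolution, as for multiplier ideals [ELSV04]. We show that different steps of this filtration are almost orthogonal, with a gain that grows linearly with their distance. To any prescribed order, the Bergman kernel is then the inverse of a finite Gram matrix whose entries are Laplace integrals. At a point of positive curvature, this is the peak section method of Tian, Ruan [Rua98] and Lu [Lu00]. Lemma 4.1 is a singular counterpart of Ruan's almost orthogonality lemma.

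### 1.1. Setting and main results

Let $X$ be a connected compact complex manifold and $F:X\to Z$ a nonconstant holomorphic map to a projective manifold. Let $(A,h_A)$ be a line bundle on $Z$ with a smooth metric of positive curvature, and put
$$(L,h)=F^*(A,h_A).$$
Let $E$ be a Hermitian holomorphic vector bundle on $X$. We integrate against
$$d\mu=|s|^2\,dV,$$
where $dV$ is a smooth volume form and $s\not\equiv0$ is a holomorphic section of a Hermitian vector bundle $S$. The main case is $s=1$. We write $B_k(x,y)$ for the reproducing kernel of $H^0(X,L^k\otimes E)$.

Every nontrivial semiample line bundle fits this setting, unless it is torsion. Indeed, if $L^m=F^*A$, then $L^{mk+r}=F^*A^k\otimes L^r$, and the last factor can be absorbed in $E$.

**Definition 1.1.** A sequence $b_k$ in a finite-dimensional vector space has a **complete expansion with denominator $d$** if there are $c\in\frac1d\mathbb Z$ and rational functions $R_j$ such that
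$$b_k=\sum_{j=0}^{J-1}k^{c-j/d}R_j(\log k)+O\big(k^{c-J/d+\varepsilon}\big)\tag{1.1}$$
for all $J\ge1$ and $\varepsilon>0$.

The coefficient of each power of $k$ in (1.1) is uniquely determined.

Let $V$ be a connected component of a fibre $F^{-1}(z)$. Choose a log resolution $\pi:Y\to X$ of the ideal $\mathfrak a=F^{-1}\mathfrak m_z\cdot\mathcal O_X$. Over a neighbourhood of $V$, write
$$\mathfrak a\,\mathcal O_Y=\mathcal O_Y\Big(-\sum a_iD_i\Big),\qquad K_{Y/X}=\sum\kappa_iD_i,\qquad d=\operatorname{lcm}(a_i).$$
Then $c_0=\min_i(\kappa_i+1)/a_i$ is the log canonical threshold of the fibre along $V$. Let $m_0$ be the largest number of divisors $D_i$ that attain this minimum and have a common point.

**Theorem 1.2.** *Let $p\in V$.*

**(a) Off-diagonal decay.** *We have $B_k(x,p)=O(k^{-\infty})$, uniformly for $x$ in compact subsets of $X\setminus V$.*

**(b) Complete expansion.** *For $x\in V$, the sequence $B_k(x,p)\in\operatorname{Hom}(E_p,E_x)$ has a complete expansion with denominator $d$.*

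**(c) Leading term.** *If $E$ is trivial and $s=1$, then*
$$B_k(p,p)\sim\frac{k^{c_0}}{Q(\log k)}+\sum_{j\ge1}k^{c_0-j/d}R_j(\log k),$$
*where $Q$ is a real polynomial of degree $m_0-1$ with positive leading coefficient.*

Theorem 2.3 gives more: a finite formula for $B_k(x,p)$ modulo $O(k^{-N})$ that is valid for all $x\in X$.

**Theorem 1.3 (Uniformity).** *The variety $F(X)$ is the disjoint union of finitely many smooth locally closed subvarieties $T$ with the following property. For each $T$, the kernel $B_k(x,y)$ has an expansion (1.1) with fixed $c$ and $d$, uniformly on compact subsets of*
$$\{(x,y)\,;\ F(x)=F(y)\in T\}.$$
*Locally, each $R_j(x,y;\lambda)$ is a quotient of two polynomials in $\lambda$ with continuous coefficients, and the denominator is bounded below for large $\lambda$.*

### 1.2. Applications to singular varieties, ramification and singular fibres

**Corollary 1.4.** *Let $X_0\subset\mathbb P^N$ be a normal projective variety of dimension $n\ge1$. Give $\mathcal O(1)$ a smooth metric with positive curvature form $\omega$. Let $B_k$ be the Bergman kernel of $H^0(X_0,\mathcal O(k))$ with respect to $\omega^n/n!$. Then $B_k(p,p)$ has a complete expansion at every $p\in X_0$, locally uniformly along the strata of a finite stratification. It begins with*
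$$B_k(p,p)\sim\frac{k^n}{(2\pi)^n\operatorname{mult}_pX_0}+\cdots .$$

**Example 1.5 (Ramification of any corank).** If $F$ is finite near $p$, then $V=\{p\}$, and Theorem 1.2 applies whatever the rank of $dF_p$. If locally $F=(z_1^{m_1},\dots,z_n^{m_n})$, then $c_0=\sum1/m_j$. For corank one we recover the exponent $n-1+1/m$ of [Chi26, Theorem 1.4].

**Example 1.6 (Elliptic surfaces).** Let $F$ be a relatively minimal elliptic fibration, so that $L$ is not big. Take $E$ trivial and $s=1$. On a fibre of each Kodaira type, with $b\ge1$, the complete expansion starts at the following order.

| $I_0$ | $I_b$ | $II$ | $III$ | $IV$ | $I_0^*$ | $I_b^*$ | $IV^*$ | $III^*$ | $II^*$ |
|---|---|---|---|---|---|---|---|---|---|
| $k$ | $\frac{k}{\log k}$ | $k^{5/6}$ | $k^{3/4}$ | $k^{2/3}$ | $k^{1/2}$ | $\frac{k^{1/2}}{\log k}$ | $k^{1/3}$ | $k^{1/4}$ | $k^{1/6}$ |

### 1.3. Non-quasihomogeneous points of finite type

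Now let $(L,h)$ be any line bundle with a smooth metric over a Hermitian manifold $X$. Let $\Theta$ be its curvature form, and take $E$ trivial and $s=1$.

**Definition 1.7.** A point $p$ is of **radial finite type** if there is $\Delta\in\mathbb N$ with the following property. Every nonconstant holomorphic curve germ $\gamma$ with $\gamma(0)=p$ satisfies
$$\gamma^*\Theta=\big(b|t|^{2m-2}+O(|t|^{2m-1})\big)\,i\,dt\wedge d\bar t$$
for some $b>0$ and some integer $1\le m\le\Delta\operatorname{ord}_0\gamma$.

This holds for sums of squares $\sum|f_j|^2$ with an isolated zero, and for torus-invariant plurisubharmonic weights of finite type (Remark 8.2).

Following [HM14], the Kodaira Laplacian $\Box_k$ has a *localized mild spectral gap* near $p$ if there are $C$ and $N_0$ such that
$$\|(\operatorname{Id}-B_k)v\|\le Ck^{N_0}\|\Box_kv\|\tag{1.2}$$
for all large $k$ and all smooth $v$ supported in a fixed neighbourhood of $p$. This holds when $X$ is compact, $h$ is semipositive and $p$ lies in the ample locus; see [HM14, Lemma 8.1] and [Chi26, §9].

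**Theorem 1.8.** *If $p$ is of radial finite type and (1.2) holds, then $B_k(p,p)$ has a complete expansion. Its leading term is $k^{c_0}/Q(\log k)$, for a rational number $c_0>0$ and a polynomial $Q\neq0$.*

In particular, the asymptotics $\frac3{4\pi^2}\frac k{\log k+\gamma}$ found on $\mathbb P^2$ in [Chi26, §11] is the first term of a complete expansion.

Two cases are not covered here. Non-radial weights such as $|z|^4+\varepsilon\operatorname{Re}(z^3\bar z)$ are excluded; the quasihomogeneous ones of good finite type are treated in [Chi26]. We also make no claim of uniformity as one stratum approaches another.

### Organization of the paper

Section 2 states a general reduction theorem, and Section 3 sets up the filtration. Section 4 proves almost orthogonality, and Section 5 deduces the reduction theorem. Sections 6 and 7 treat pullbacks and uniformity. Section 8 treats radial points.

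## 2. General reduction framework

In Sections 2–5, $X$ need not be compact and $h$ is any smooth metric on $L$. The kernel $B_k$ is that of the space of $L^2$ holomorphic sections of $L^k\otimes E$. Let $V\subset X$ be a nonempty compact analytic set of positive codimension. We assume that $L$ has a holomorphic frame $e$ near $V$, and write $|e|_h^2=e^{-\varphi}$.

**Definition 2.1.** The weight $\varphi$ is **monomial along $V$** if there are integers $a_i\ge1$ and a proper modification $\pi:Y\to U$ of a neighbourhood of $V$, with $Y$ smooth, such that:

1. $\pi^{-1}(V)=\bigcup D_i$ is a divisor with simple normal crossings;
2. in local coordinates with $D_i=\{y_i=0\}$ for $i\le r$, we have $\varphi\circ\pi=|y^a|^2u$, where $y^a=\prod_{i\le r}y_i^{a_i}$ and $u$ is continuous and positive.

Then $\varphi=0$ on $V$. We always take $U$ relatively compact and so small that $\varphi>0$ on $\overline U\setminus V$. Let $M$ be the space of germs along $V$ of holomorphic sections of $E$.

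**Definition 2.2.** The **extension property** holds if, for every $f\in M$ and every small $U$, there are global $L^2$ holomorphic sections $\sigma_k$ with
$$\|\sigma_k-\mathbf 1_Ufe^k\|=O(k^{-\infty}).$$

For holomorphic sections of $E$ on $U$, put
$$\langle f,g\rangle_k=\int_U\langle f,g\rangle e^{-k\varphi}d\mu,\qquad\|f\|_k^2=\langle f,f\rangle_k.$$

**Theorem 2.3 (Reduction to a finite Gram matrix).** *Assume that $\varphi$ is monomial along $V$ and that the extension property holds. Let $d=\operatorname{lcm}(a_i)$. For every $N$ there are finitely many $f_\alpha\in M$, independent of $k$, whose Gram matrix $G_{\alpha\beta}=\langle f_\beta,f_\alpha\rangle_k$ has the following properties.*

**(a)** *Uniformly for $p\in V$ and for $x$ in compact subsets of $X$,*
$$B_k(x,p)=\mathbf 1_U(x)\sum_{\alpha,\beta}(G^{-1})_{\alpha\beta}\,(f_\alpha e^k)(x)\otimes(f_\beta e^k)(p)^*+O(k^{-N}).$$

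**(b)** *The entries of $G^{-1}$ have complete expansions with denominator $d$.*

**(c)** *If $E$ is trivial and $V$ is connected, then the leading term of $B_k(p,p)$ is the inverse of the leading term $k^{-c_0}Q(\log k)$ of $\int_Ue^{-k\varphi}d\mu$.*

## 3. Preliminaries, notation and set-up

We write $A\lessapprox B$ if $A\le C(\log k)^CB$ for large $k$. The constant $C$ may depend on finitely many fixed germs, but not on $k$. Lebesgue measure in coordinates is $d\lambda$.

### 3.1. The filtration

For $f\in M$, put
$$\tilde f=\pi^*(f\otimes s)\cdot\operatorname{Jac}\pi.$$
This is a holomorphic section of $\pi^*(E\otimes S)\otimes K_{Y/X}$. For a suitable smooth metric on this bundle and a smooth volume form $dV_Y$,
$$\langle f,g\rangle_k=\int_{\pi^{-1}(U)}\langle\tilde f,\tilde g\rangle e^{-k\varphi\circ\pi}dV_Y.$$
The **level** of $f$ is
$$\ell(f)=\min_i\frac{\operatorname{ord}_{D_i}\tilde f+1}{a_i}\in\tfrac1d\mathbb N\cup\{\infty\}.$$
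For $c\in\frac1d\mathbb N$, let $M^c=\{f\,;\ \ell(f)\ge c\}$ and $c^+=c+1/d$.

Consider the leading coefficients of $\tilde f$, of order $ca_i-1$, along those $D_i$ with $ca_i\in\mathbb N$. They embed $M^c/M^{c^+}$ in a finite sum of spaces of sections of vector bundles over the compact manifolds $D_i$. Hence this quotient is finite-dimensional. Fix a complement $W_c$ of $M^{c^+}$ in $M^c$.

Let $\kappa_i=\operatorname{ord}_{D_i}(\pi^*s\cdot\operatorname{Jac}\pi)$, and put
$$c_0=\min_i\frac{\kappa_i+1}{a_i},\qquad c_*=\max_i\frac{\kappa_i+1}{a_i}.$$
If $\ell(f)>c_*$, then $\pi^*f$ vanishes on every $D_i$. Thus
$$\ell(f)>c_*\ \Longrightarrow\ f|_V=0.\tag{3.1}$$

### 3.2. Charts and admissible functions

Cover $\pi^{-1}(V)$ by finitely many coordinate polydiscs that are relatively compact in $\pi^{-1}(U)$. We require that each meets only the divisors through its centre, and that $\max u<2\min u$ on each. Take smooth cut-off functions supported in these charts whose sum is $1$ near $\pi^{-1}(V)$. Where their sum differs from $1$, the weight $e^{-k\varphi}$ is exponentially small.

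In a chart, write $y_i=\rho_ie^{i\theta_i}$ for $i\le r$, and let $y''$ denote the other coordinates. Put
$$\nu=2\max a_i+1,\qquad\delta=\frac1{2\nu}.$$

A function is **admissible** if it is smooth in $(\rho,\theta,y'')$ up to $\rho_i=0$ and satisfies the following condition for all $i\le r$ and $j\ge0$. Its Taylor coefficient of $\rho_i^j$ at $\rho_i=0$ is a trigonometric polynomial in $\theta_i$ whose frequencies $l$ satisfy
$$|l|\le\nu j,\qquad l\equiv j\pmod2.$$
Smooth functions of $y$ are admissible. By the chain rule, so are smooth functions of finitely many admissible functions.

**Lemma 3.1.** *The function $u$ is admissible.*

*Proof.* The function $\varphi\circ\pi$ is smooth and $O(\rho^{2a})$. By Taylor's formula, $u=\rho^{-2a}\varphi\circ\pi$ is smooth in polar coordinates. Its coefficient of $\rho_i^j$ comes from the coefficient of $\rho_i^{j+2a_i}$ in $\varphi\circ\pi$. It therefore has frequencies $l\equiv j\pmod2$ with $|l|\le j+2a_i$, and $j+2a_i\le\nu j$ for $j\ge1$. For $j=0$, the coefficient is independent of $\theta_i$ because $u$ is continuous on $Y$. ∎

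### 3.3. Two elementary estimates

Suppose $(\gamma_i+1)/a_i\ge\sigma>0$ for all $i\le r$. Then, for every $b>0$,
$$\int\rho^{2\gamma}e^{-bk\rho^{2a}}d\lambda\le C\int(\rho^{2a})^\sigma e^{-bk\rho^{2a}}\prod_{i\le r}\frac{d\rho_i}{\rho_i}\lessapprox k^{-\sigma},\tag{3.2}$$
where the integrals are taken over a chart.

Next, let $g$ be a holomorphic section of $L^k\otimes E$ on the ball of radius $1/k$ about $x$. Locally uniformly in $x$,
$$|g(x)|^2\le Ck^{N_1}\int_{B(x,1/k)}|g|^2d\mu,\tag{3.3}$$
with $N_1$ independent of $k$. Indeed, the weight of $h^k$ varies by $O(1)$ on this ball, so the mean value inequality bounds $g\otimes s$ on the half ball. By Weierstrass preparation, a complex line through $x$ contains a circle about $x$, of radius between $1/8k$ and $1/4k$, on which $|s|$ is at least a fixed negative power of $k$. The maximum principle then gives (3.3).

## 4. Almost orthogonality

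The estimate below is uniform in the second section. This is what allows us to discard all high levels at once.

**Lemma 4.1.** *Let $c\le c'$, and let $f\in M^c$ be holomorphic near $\overline U$. For all holomorphic sections $g$ on $U$ with $\ell(g)\ge c'$,*
$$|\langle f,g\rangle_k|\lessapprox k^{-c/2-\delta(c'-c)}\|g\|_k,$$
*with a constant independent of $g$.*

*Proof.* By the Cauchy–Schwarz inequality, the region away from $V$ contributes an exponentially small multiple of $\|g\|_k$. So it suffices to consider one chart. Put
$$\alpha_i=\lceil ca_i\rceil-1,\qquad\beta_i=\lceil c'a_i\rceil-1,\qquad\tau=k\rho^{2a}.$$
Then $y^\alpha$ divides $\tilde f$, and $y^\beta$ divides $\tilde g$. The contribution of the chart has the form
$$I=\int y^\alpha\,\Xi_\tau\cdot\overline{\tilde g}\;d\lambda,\qquad\Xi_\tau=\Xi_0\,e^{-\tau u},$$
where $\Xi_0$ is a fixed smooth vector-valued function with compact support.

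Treat $\tau\ge0$ as an independent parameter. By Lemma 3.1, $\Xi_\tau$ is admissible. Each of its $\rho$-derivatives is bounded by $C(1+\tau)^Ce^{-\tau\min u}$.

Let $\mathcal T_i$ take the Taylor polynomial in $\rho_i$ consisting of the degrees $j$ with $\nu j<\beta_i-\alpha_i$. Write
$$\Xi_\tau=\Xi'_\tau+\Xi''_\tau,\qquad\Xi'_\tau=\prod_{i\le r}(1-\mathcal T_i)\,\Xi_\tau.$$
Every term of $\Xi''_\tau$ involves some $\mathcal T_i$. After multiplication by $y^\alpha$, such a term has only frequencies less than $\beta_i$ in $\theta_i$. The function $\tilde g$ has only frequencies at least $\beta_i$ in $\theta_i$. Since $\tau=k\rho^{2a}$ is constant on each torus $\{\rho=\text{const}\}$, the term $\Xi''_\tau$ contributes zero to $I$.

Taylor's formula gives
$$|y^\alpha\Xi'_\tau|\le C\rho^\gamma(1+\tau)^Ce^{-\tau\min u},\qquad\gamma_i=\alpha_i+\frac{\beta_i-\alpha_i}\nu.$$
We also have $\int|\tilde g|^2e^{-\tau\max u}d\lambda\le C\|g\|_k^2$. Since $2\min u>\max u$, the Cauchy–Schwarz inequality yields
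$$|I|^2\le C\|g\|_k^2\int\rho^{2\gamma}e^{-b\tau}d\lambda$$
for some $b>0$. Finally,
$$\frac{\gamma_i+1}{a_i}\ge\Big(1-\frac1\nu\Big)c+\frac{c'}\nu=c+2\delta(c'-c).$$
The lemma follows from (3.2). ∎

Taking $g=f$ and $c'=c$, we get
$$\|f\|_k\lessapprox k^{-c/2}\qquad(f\in M^c).\tag{4.1}$$

## 5. Full asymptotic expansion: proof of Theorem 2.3

### 5.1. The Gram matrix

The next lemma is the classical expansion of Laplace integrals [AGV88], with an admissible factor in the phase.

**Lemma 5.1.** *For fixed $f,g\in M$, there are polynomials $P_j$ of degree less than $n$ such that*
$$\langle f,g\rangle_k\sim\sum_{j\ge1}k^{-j/d}P_j(\log k).$$

*Proof.* Consider one chart, and put $I(k)=\int\Xi_0e^{-k\rho^{2a}u}d\lambda$ with $\Xi_0$ smooth and compactly supported. For small $\operatorname{Re}\zeta>0$,
$$\int_0^\infty k^{\zeta-1}I(k)\,dk=\Gamma(\zeta)\int\Xi_0\,u^{-\zeta}\rho^{-2\zeta a}d\lambda.$$

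The function $\Xi_0u^{-\zeta}$ is admissible, so its odd Taylor coefficients in $\rho_i$ have no frequency zero. After integration in $\theta$ and $y''$, only even powers of each $\rho_i$ remain in the Taylor expansion.

Taylor's formula now continues the right-hand side meromorphically to $\operatorname{Re}\zeta>0$. Its poles lie at the points $j/a_i$, $j\ge1$, and have order at most $r\le n$. The integral grows polynomially in vertical strips, while $\Gamma$ decays exponentially. Mellin inversion and a shift of the contour give the expansion. ∎

Fix $c\ge c_*$, and let $W=\bigoplus_{c'\le c}W_{c'}$. Choose a basis $(f_\alpha)$ of $W$ made of bases of the summands. Let $c_\alpha$ be the level of $f_\alpha$, and shrink $U$ so that all $f_\alpha$ are holomorphic near $\overline U$. Put
$$\widehat G_{\alpha\beta}=k^{(c_\alpha+c_\beta)/2}G_{\alpha\beta}.$$

**Lemma 5.2.** *There is $b>0$ such that $\widehat G\ge b\operatorname{Id}$ for large $k$. Moreover,*
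$$|\widehat G_{\alpha\beta}|+|(\widehat G^{-1})_{\alpha\beta}|\lessapprox k^{-\delta|c_\alpha-c_\beta|},\tag{5.1}$$
*and the entries of $G^{-1}$ have complete expansions with denominator $d$.*

*Proof.* The bound for $\widehat G_{\alpha\beta}$ follows from Lemma 4.1 and (4.1). In particular, the entries between different levels tend to zero. So it suffices to prove the lower bound on each $W_{c'}$.

For each $i$ with $c'a_i\in\mathbb N$, take a small chart that meets only $D_i=\{y_1=0\}$. Choose these charts disjoint. For $f\in W_{c'}$, write $\tilde f=y_1^{c'a_i-1}f^\sharp$ in the chart, and substitute $y_1\mapsto k^{-1/2a_i}y_1$. The contribution of the chart to $k^{c'}\|f\|_k^2$ converges to the integral of $|f^\sharp|^2$ against a positive density on an open part of $D_i$. The sum of these limits is positive definite on $W_{c'}$, because $W_{c'}\cap M^{c'+1/d}=0$. This proves $\widehat G\ge b\operatorname{Id}$.

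Now consider the conjugate matrix with entries $k^{\delta c_\alpha}\widehat G_{\alpha\beta}k^{-\delta c_\beta}$. Its entries are $\lessapprox1$, and its determinant is bounded below. By Cramer's rule, the entries of its inverse are $\lessapprox1$. Hence
$$|(\widehat G^{-1})_{\alpha\beta}|\lessapprox k^{-\delta(c_\alpha-c_\beta)}.$$
Hermitian symmetry gives (5.1).

By Lemma 5.1, $\det G$ and all cofactors of $G$ have expansions in powers of $k^{-1/d}$, with polynomials in $\log k$ as coefficients. Since $\det\widehat G$ is $\lessapprox1$ and bounded below,
$$\det G=k^{-\sum c_\alpha}\big(P(\log k)+O(k^{-1/d+\varepsilon})\big),$$
where the polynomial $P(\lambda)$ is bounded below for large $\lambda$. Expanding $1/\det G$ in a geometric series proves the last assertion. The denominators are powers of $P$. ∎

### 5.2. Proof of Theorem 2.3

Part (b) is contained in Lemma 5.2. To prove (a), fix $p\in V$ and a unit vector $\xi\in E_p$. Let $\kappa\in W$ represent the functional $w\mapsto\langle w(p),\xi\rangle$ on $W$. Explicitly,
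$$\kappa=\sum_\alpha x_\alpha f_\alpha,\qquad x_\alpha=\sum_\beta(G^{-1})_{\alpha\beta}\langle\xi,f_\beta(p)\rangle.$$
By (3.1), only indices with $c_\beta\le c_*$ contribute. So (5.1) gives
$$|x_\alpha|\lessapprox k^{(c_\alpha+c_*)/2-\delta(c_\alpha-c_*)}.\tag{5.2}$$

Let $ge^k$ be a global $L^2$ holomorphic section, written in the frame $e$ on $U$. Decompose
$$g=w+g',\qquad w\in W,\quad\ell(g')\ge c^+.$$
Lemma 4.1 and the lower bound for $\widehat G$ give
$$|\langle w,g'\rangle_k|\lessapprox k^{-\delta/d}\|w\|_k\|g'\|_k.$$
Therefore $\|g'\|_k\le2\|g\|_k$ for large $k$, uniformly in $g$. Combining Lemma 4.1 with (5.2), we obtain
$$|\langle g',\kappa\rangle_k|\lessapprox\sum_\alpha|x_\alpha|\,k^{-c_\alpha/2-\delta(c-c_\alpha)}\|g'\|_k\lessapprox k^{c_*/2-\delta(c-c_*)}\|g\|_k.$$

Given $N'$, choose $c$ so large that the last exponent is less than $-N'$. Since $g'(p)=0$,
$$\langle g(p),\xi\rangle=\langle w,\kappa\rangle_k=\langle g,\kappa\rangle_k+O(k^{-N'})\|g\|_k.$$

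The coefficients $x_\alpha$ grow at most polynomially. The extension property therefore gives a global holomorphic section $\sigma$ with $\|\sigma-\mathbf 1_U\kappa e^k\|=O(k^{-\infty})$. This section represents evaluation at $p$ up to a functional of norm $O(k^{-N'})$. Hence
$$\big\|B_k(\cdot,p)(\xi e^k)-\mathbf 1_U\kappa e^k\big\|=O(k^{-N'}).$$

Near $V$ the difference is holomorphic, and we apply (3.3) to it. Away from $V$ the section $\kappa e^k$ is exponentially small, and we apply (3.3) to $B_k(\cdot,p)$ itself. Taking $N'\ge N+N_1$ proves (a).

For (c), note that a holomorphic function near $V$ is constant on $V$. If it vanishes there, its level exceeds $c_0=\ell(1)$. We may therefore take $f_1=1$ as a basis of $W_{c_0}$, and all other $f_\alpha$ vanish on $V$. By (a) and Lemma 5.2,
$$B_k(p,p)=(G^{-1})_{11}+O(k^{-N}),\qquad(G^{-1})_{11}=\frac{1+O(k^{-\delta/2d})}{G_{11}}.$$
Since $G_{11}=\int_Ue^{-k\varphi}d\mu$, this proves (c). ∎

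## 6. Pullbacks: Theorem 1.2 and Corollary 1.4

Choose coordinates $w$ centred at $z$ and a frame $e_A$ of $A$ whose weight is
$$\psi(w)=|w|^2+O(|w|^3).$$
Put $e=F^*e_A$ and $\varphi=\psi\circ F$.

**Lemma 6.1.** *The weight $\varphi$ is monomial along $V$, and the extension property holds.*

*Proof.* On the log resolution we have locally $w\circ F\circ\pi=y^a\mathbf w$, where $\mathbf w$ is a nowhere vanishing holomorphic vector. Thus
$$u=|\mathbf w|^2+O(|y^a|)$$
is continuous and positive near the divisor.

The sheaf $F_*E$ is coherent by Grauert's theorem. By Serre's theorem, $F_*E\otimes A^{k_0}$ is generated by global sections $s_1,\dots,s_q$ for some $k_0$. We regard them as sections of $E\otimes L^{k_0}$.

Extend $f\in M$ by zero near the other components of the fibre. Then, near $F^{-1}(z)$,
$$fe^{k_0}=\sum_j(g_j\circ F)\,s_j,$$
with $g_j$ holomorphic near $z$.

Let $\chi$ be a cut-off function equal to $1$ near $z$. Choose its support in a small ball on which the $g_j$ are defined and $\psi\ge|w|^2/2$. Then $\bar\partial(\chi g_je_A^{k-k_0})$ is exponentially small. Hörmander's $L^2$ estimate on $Z$ and interior elliptic estimates give sections $\sigma_{j,k}\in H^0(Z,A^{k-k_0})$ that are exponentially close to $\chi g_je_A^{k-k_0}$ in the supremum norm. The sections
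$$\sigma_k=\sum_j(F^*\sigma_{j,k})\,s_j$$
have the required property. ∎

*Proof of Theorem 1.2.* Apply Theorem 2.3. On compact subsets of $X\setminus V$, the finite sum in Theorem 2.3(a) is exponentially small. This gives (a). For $x\in V$, the sum is a fixed linear combination of the entries of $G^{-1}$. Since $N$ is arbitrary and the coefficients in (1.1) are unique, this gives (b).

For (c), Theorem 2.3(c) leaves only the degree of $Q$ to be determined. In each chart, $\int e^{-k\varphi}dV$ is comparable to $\int\rho^{2\kappa}e^{-k\rho^{2a}}d\lambda$. The Mellin transform of the latter is a constant multiple of
$$\frac{\Gamma(\zeta)}{\prod_{i\le r}(\kappa_i+1-\zeta a_i)}.$$
The largest order of a pole at $\zeta=c_0$, over all charts, is $m_0$. Hence $\deg Q=m_0-1$. ∎

*Proof of Corollary 1.4.* Let $F:X\to X_0\subset\mathbb P^N$ be a resolution. By normality, the fibres of $F$ are connected and
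$$H^0(X_0,\mathcal O(k))=H^0(X,F^*\mathcal O(k)).$$
The measure $F^*\omega^n/n!$ has the form $|s|^2dV$ with $s=\Lambda^ndF$. So Theorem 1.2(b) and Theorem 1.3 apply. By Thie's theorem, the Lelong number of $X_0$ at $p$ is its multiplicity. Hence
$$\int_{X_0\cap U}e^{-k\psi}\,\frac{\omega^n}{n!}=\operatorname{mult}_pX_0\,\Big(\frac{2\pi}k\Big)^n(1+o(1)).$$
Theorem 2.3(c) gives the leading term. ∎

## 7. Uniformity along strata: Theorem 1.3

In this section $V_z=F^{-1}(z)$ is the whole fibre, and $M_z^c$ is the corresponding filtration. We need one Zariski open set on which all levels vary regularly at the same time.

**Proposition 7.1.** *Every irreducible subvariety $T_0\subset F(X)$ contains a smooth dense Zariski open set $T$ with the following properties.*

1. *The ideals of the fibres $V_z$, $z\in T$, have log resolutions that form a holomorphic family. Their divisors have relative simple normal crossings, and the numbers $a_i$ and $\kappa_i$ are constant.*
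2. *For every $c$ and every $z_0\in T$, there are finitely many sections $f_\alpha(x,z)$, holomorphic near $V_{z_0}\times\{z_0\}$, that give a basis of $M_z^c/M_z^{c^+}$ for each $z\in T$ near $z_0$.*

*Proof.* Let $\widetilde T\to T_0$ be a projective resolution. Let $\mathcal I$ be the ideal of its graph in $Z\times\widetilde T$. Take a log resolution $\Pi:\mathcal Y\to X\times\widetilde T$ of the pullback of $\mathcal I$, and write
$$\mathcal I\mathcal O_{\mathcal Y}=\mathcal O\Big(-\sum a_i\mathcal D_i\Big).$$
Let $\Phi:\mathcal Y\to Z\times\widetilde T$ be the induced map. Generic smoothness, applied to $\mathcal Y$ and to all intersections of the $\mathcal D_i$, gives (1) on a Zariski open set $T$.

For $c\in\frac1d\mathbb N$, define
$$\mathcal F^c=\Pi^*(E\otimes S)\otimes K_{\mathcal Y/X\times\widetilde T}\Big(-\sum(\lceil ca_i\rceil-1)\mathcal D_i\Big),\qquad\mathcal Q^c=\mathcal F^c/\mathcal F^{c^+}.$$
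The sheaf $\mathcal Q^c$ is a vector bundle on a reduced union of some of the $\mathcal D_i$, so it is flat over $T$.

Let $\mathcal M^c\subset(F\times\operatorname{id})_*E$ consist of the sections $f$ with $\tilde f\in\mathcal F^c$. We have an injection
$$\mathcal M^c/\mathcal M^{c^+}\hookrightarrow\Phi_*\mathcal Q^c.\tag{7.1}$$
Both sheaves are annihilated by $\mathcal I$, so we regard them as sheaves on $\widetilde T$.

The map $\Phi$ factors through the blow-up of $\mathcal I$, and $\mathcal Q^{c+1}$ is the twist of $\mathcal Q^c$ by the pullback of the relatively ample bundle $\mathcal O(1)$ of this blow-up. By the finiteness theorems of Grauert and Serre, each
$$\bigoplus_{j\ge0}R^q\Phi_*\mathcal Q^{c+j}$$
is a finitely generated graded module over $\bigoplus_j\mathcal I^j/\mathcal I^{j+1}$. These modules are algebraic by GAGA. The direct sums of the left-hand sides of (7.1), and of the cokernels, are then finitely generated too.

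There are only finitely many classes of $c$ modulo $1$. By generic freeness [Eis95, Theorem 14.4], we can shrink $T$ once so that all these graded pieces are locally free, for all $c$. Base change [BS76, Chapter III] then identifies the fibre of $\Phi_*\mathcal Q^c$ at $z$ with $H^0(Y_z,\mathcal Q^c|_{Y_z})$. Since the cokernel is locally free, (7.1) remains injective on each fibre.

Lift a local frame of $\mathcal M^c/\mathcal M^{c^+}$ to sections $f_\alpha$ of $\mathcal M^c$. By this injectivity, their restrictions are linearly independent in $M_z^c/M_z^{c^+}$.

It remains to see that they span. Every $f\in M_z$ extends, constantly in the parameter, to a germ of $\mathcal M^{1/d}$. Modulo $\mathcal M^{c^+}$, this germ is a combination of the lifted frames of levels at most $c$. Restrict to the parameter $z$. If $f\in M^c_z$, linear independence shows that the terms of level less than $c$ vanish. This proves (2). ∎

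*Proof of Theorem 1.3.* By Noetherian induction, Proposition 7.1 gives a finite partition of $F(X)$. Fix a stratum $T$, a point $z_0\in T$ and an order $N$.

Choose the frame $e_A$ and the coordinates of Section 6 to depend smoothly on $z$. This only involves the $2$-jet of the weight at $z$. In the family of resolutions, $u$ is then admissible and smooth in $z$. The numbers $d$, $\delta$ and $c_*$ are constant on $T$, so one truncation level $c$ works for all $z$. Use the bases from Proposition 7.1(2).

The constants in Lemmas 4.1 and 5.1 depend on finitely many derivatives of these data. They are therefore uniform near $z_0$, and the polynomials $P_j$ have coefficients continuous in $z$. The limit forms in the proof of Lemma 5.2 are positive definite and continuous in $z$. Hence the lower bounds for $\widehat G$ and $P$ are uniform. In Lemma 6.1, the functions $g_j$ can be chosen continuously in $z$, so the extension property is uniform as well.

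Thus Theorem 2.3(a) and (b) hold uniformly for $z$ near $z_0$. The values $f_\alpha(x,z)$ are continuous, and the local expansions agree on overlaps by uniqueness. ∎

## 8. On radial finite type: Theorem 1.8

Take coordinates centred at $p$. Choose the frame $e$ so that the Taylor polynomial $P$ of $\varphi$ of degree $2\Delta$ has no pluriharmonic terms. For every nonconstant curve $\gamma$ through $0$, the function $P\circ\gamma$ has no harmonic terms. So Definition 1.7 gives
$$P\circ\gamma=b|t|^{2m}+O(|t|^{2m+1}),\qquad b>0,\quad m\le\Delta\operatorname{ord}_0\gamma.\tag{8.1}$$

**Proposition 8.1.** *The weight $\varphi$ is monomial along $\{p\}$.*

*Proof.* We use Zariski's method of local uniformization followed by compactness.

Consider all projective birational morphisms $\pi:Y\to\mathbb C^n$ with $Y$ smooth. They form a directed system. The inverse limit $\mathcal V$ of the fibres $\pi^{-1}(0)$, taken with their Euclidean topology, is compact.

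Call a point of $\pi^{-1}(0)$ *good* if, near it, $P\circ\pi=|g|^2u$ with $g$ holomorphic and $u$ continuous and positive. Goodness is an open condition, and it is preserved by pullback to higher models. We first show that every $\xi=(\xi_Y)\in\mathcal V$ is good on some model.

*Step 1: a dominant monomial.* Every rational function becomes a morphism to $\mathbb P^1$ on some model. Hence the union of the algebraic local rings $\mathcal O_{Y,\xi_Y}$ is a valuation ring with residue field $\mathbb C$. The space of polynomials of degree at most $2\Delta$ that vanish at $0$ therefore has a basis $(f_j)$ with pairwise distinct values. Write
$$P=\sum c_{jl}f_j\bar f_l.$$

Choose $Y$ and coordinates $y$ at $\xi_Y$ so that each $f_j$ is a unit times a monomial $y^{\alpha_j}$, and so that the products $f_jf_l$ are totally ordered by divisibility. The exponents $\alpha_j$ are distinct. Let $\beta$ be the least of the sums $\alpha_j+\alpha_l$ with $c_{jl}\ne0$. Then
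$$P\circ\pi=\sum_{\alpha_j+\alpha_l=\beta}c'_{jl}\,y^{\alpha_j}\bar y^{\alpha_l}+(\text{terms }y^\mu\bar y^{\mu'}\text{ with }\mu+\mu'\ge\beta,\ \mu+\mu'\neq\beta),$$
and the first sum is nonzero.

Apply (8.1) to the image of the curve $y_i=t^{w_i}$, where the positive integers $w_i$ make the numbers $w\cdot\alpha_j$ distinct. It shows that the first sum is a single term $b|y^a|^2$ with $b>0$. Thus $P\circ\pi=|y^a|^2u$, where $u$ is smooth in polar coordinates and positive near $\xi_Y$.

*Step 2: continuity of $u$.* Suppose $a_i>0$. The hypersurface $\{y_i=0\}$ maps to $0$, since otherwise $P$ would vanish on a nonconstant curve through $0$. Apply (8.1) to the lines in the $y_i$-direction through general points of this hypersurface. It shows that $u|_{\rho_i=0}$ is independent of $\theta_i$. Hence $u$ is continuous in $y$, and $\xi_Y$ is good.

*Step 3: one model.* By compactness of $\mathcal V$, finitely many models suffice. Take a model that dominates them and on which the maximal ideal $\mathfrak m$ of $0$ becomes a divisor with simple normal crossings. All points of $\pi^{-1}(0)$ are then good. By (8.1), each $g$ vanishes exactly on $\pi^{-1}(0)$, so it is a unit times a monomial $y^a$.

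Applying (8.1) to curves transversal to $D_i$ gives $a_i\le\Delta\operatorname{ord}_{D_i}\mathfrak m$. Hence $|z|^{2\Delta}\le CP(z)$ near $0$. Since $\varphi-P=O(|z|^{2\Delta+1})$, the ratio $\varphi/P$ tends to $1$ at $0$. So $\varphi\circ\pi/|y^a|^2$ is continuous and positive. ∎

*Proof of Theorem 1.8.* Let $f$ be a holomorphic germ at $p$, and let $\chi$ be a cut-off function with small support that equals $1$ near $p$. By Proposition 8.1, $\varphi$ is bounded below by a positive constant on the support of $d\chi$. Hence $\Box_k(\chi fe^k)$ is exponentially small. By (1.2), the sections $B_k(\chi fe^k)$ give the extension property. Theorem 2.3 with $V=\{p\}$ completes the proof. ∎

**Remark 8.2.** Definition 1.7 is immediate for $\sum|f_j|^2$ with an isolated zero. It is unaffected by terms of strictly higher order along every curve. This covers the torus-invariant models of [Chi26, §11].

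Now let $\varphi$ be torus-invariant, plurisubharmonic and of finite type, with $\varphi(0)=0$. Its Taylor series contains a pure power of each $|z_j|^2$. Consider a curve with $\gamma_j=\zeta_jt^{w_j}+\cdots$ and $\zeta_j\ne0$, after discarding the coordinates that vanish identically. Let $\varphi_w$ be the part of the Taylor series of lowest $w$-weight. It is nonzero, nonnegative and convex in the variables $\log|z_j|$.

If $\varphi_w(\zeta)=0$, then homogeneity makes this convex function vanish on a line with direction $w$. It is then constant on all parallel lines, and homogeneity forces $\varphi_w\equiv0$, a contradiction. So $\varphi\circ\gamma$ begins with $\varphi_w(\zeta)|t|^{2m}$, where $\varphi_w(\zeta)>0$. The pure powers bound $m/\operatorname{ord}_0\gamma$, so $p$ is of radial finite type.
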